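\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\cc}{\mathrm{c}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[A Weyl--von Neumann Theorem for Jacobi Matrices]
{A Weyl--von Neumann Theorem for Jacobi Matrices and the Cost of
Removing Continuous Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove analogs of the theorems of Weyl--von Neumann, Kuroda, and
Carey--Pincus within the class of Jacobi matrices, with $\ell^2$ in the
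role of the trace class. For every bounded Jacobi matrix, an arbitrarily
small square summable change of the diagonal removes all singular
continuous spectrum and creates no absolutely continuous spectrum. If
$t^2$ is replaced by any gauge which is $o(t^2)$, the spectrum can be made
pure point. The cost of lowering the spectral density is, for every
background, at most of the order which the sum rules force on the free
matrix.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

How much of the spectral type of a Jacobi matrix can be changed by a small
change of its entries? Sum rules give obstructions near the free matrix.
Our subject is the opposite direction, and we impose no condition on the
matrix except boundedness.

Throughout, $J$ is a bounded Jacobi matrix ($a_n>0$, $b_n\in\bbR$),
\begin{equation}\label{1.1}
J=\begin{pmatrix}
b_1&a_1&0&\dots\\
a_1&b_2&a_2&\dots\\
0&a_2&b_3&\dots\\
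\dots&\dots&\dots&\dots
\end{pmatrix}
\end{equation}
and $J_0$ is the matrix with $a_n\equiv1$, $b_n\equiv0$. The spectral
measure of $J$ is that of the cyclic vector $\delta_1$. We write $\mu_\pp$
and $\mu_\cc$ for the pure point and continuous parts of a measure $\mu$.
By $\Sigma(J)$ we mean the set where the density of the absolutely
continuous (a.c.) part of the spectral measure is positive; inclusions
between such sets are understood up to Lebesgue null sets. A
\emph{potential} is a real sequence $W$, regarded as a diagonal matrix.

For general self-adjoint operators, the dividing line is the trace class.
The a.c.\ part is invariant under trace class perturbations
(Kato--Rosenblum). In any strictly weaker cross norm, an arbitrarily small
perturbation produces pure point spectrum (Weyl--von Neumann, Kuroda); see
\cite[Ch.~X]{Kato}. If the spectrum is singular to begin with, a small
trace class perturbation is enough (Carey--Pincus \cite{CP}). The
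perturbations in the last two results are built from spectral projections,
and they destroy the form \eqref{1.1}.

For Jacobi matrices, the sum rules of Deift--Killip \cite{DK},
Killip--Simon \cite{KS}, and Simon--Zlato\v{s} \cite{SZ} move the line:
the a.c.\ spectrum of $J_0$ survives every $\ell^2$ perturbation. We will
show that the other two classical theorems have counterparts at this same
line. The first is our main result.

\begin{main}\label{T1}
For every bounded Jacobi matrix $J$ and every $\varepsilon>0$, there is a
potential $W$ with
\[
\sum_{n=1}^\infty W_n^2<\varepsilon
\]
such that $J+W$ has no singular continuous spectrum and
$\Sigma(J+W)\subset\Sigma(J)$. In particular, if the spectrum of $J$ is
purely singular, then $J+W$ has a complete set of eigenvectors.
\end{main}

\noindent\emph{Remarks.}
1. The theorem fails if $\ell^2$ is replaced by $\ell^1$, even when the
$a_n$ may be changed too (Proposition~\ref{P7.2}). We have not settled the
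case of $\ell^p$ with $1<p<2$.

2. We do not assert that all of $\Sigma(J)$ is retained.

3. Simon--Wolff \cite{SW} determine when almost every rank one
perturbation has pure point spectrum. Kiselev--Last--Simon \cite{KLS2} and
Breuer--Last \cite{BL} give conditions under which singular spectral types
are \emph{stable} under rapidly decaying or random perturbations. The
potential in Theorem~\ref{T1} has to be adapted to $J$.

\begin{main}\label{T2}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ obey $\varphi(0)=0$ and
$\varphi(t)=o(t^2)$ as $t\downarrow0$. For every bounded Jacobi matrix $J$
and every $\varepsilon>0$, there is a potential with $W_n\to0$,
$\|W\|_\infty<\varepsilon$, and $\sum_n\varphi(|W_n|)<\varepsilon$, such
that $J+W$ has pure point spectrum.
\end{main}

By \cite{DK,KS}, this is false for $\varphi(t)=t^2$. The closest earlier
results we know concern random potentials. Those of size $n^{-\alpha}$,
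$\alpha<\frac12$, produce pure point spectrum (Simon \cite{S82},
Delyon--Simon--Souillard \cite{DSS}; see Damanik--Gorodetski \cite{DG} for
this method in the presence of a background). At size $n^{-1/2}$ they can
leave singular continuous spectrum \cite{KLS1}, although this size already
violates the condition of Theorem~\ref{T2} when
$\varphi(t)=t^2/\ln(1/t)$ for small $t$.

Theorem~\ref{T1} is the case of large $\Lambda$ in the following estimate.

\begin{main}\label{T3}
There is an absolute constant $C$ with the following property. Let $J$ be a
bounded Jacobi matrix, $\Sigma=\Sigma(J)$, and $\Lambda,\varepsilon>0$.
Then there is a potential with $\|W\|_\infty<\varepsilon$ and
\begin{equation}\label{1.2}
\sum_{n=1}^\infty W_n^2\le
C\,\|J\|\,|\Sigma|\,\ln\Bigl(1+\frac1{\Lambda|\Sigma|}\Bigr)+\varepsilon
\end{equation}
such that the spectral measure $\mu$ of $J+W$ obeys
\begin{equation}\label{1.3}
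d\mu_\cc\le\Lambda\chi_\Sigma(E)\,dE
\end{equation}
If $|\Sigma|=0$, the first term on the right of \eqref{1.2} is read as
zero.
\end{main}

One can view \eqref{1.2} as a converse to the sum rule inequality. For
$J=J_0$, the $P_2$ sum rule shows that \eqref{1.3} requires
$\sum W_n^2\ge2\ln(1/\Lambda)-O(1)$ (Proposition~\ref{P7.1}). Up to a
constant factor, then, no Jacobi matrix holds on to its continuous spectrum
more firmly than $J_0$ does.

The exponent $2$ enters our proof through the next result, in which the
constant does not depend on the matrix at all.

\begin{main}\label{T4}
There is an absolute constant $C_0$ such that for every finite or bounded
Jacobi matrix $J$, every $E_0\in\bbR$, and every $g>0$, there is a
potential with
\[
\|W\|_\infty\le C_0g\qquad\text{and}\qquad
\dist(E_0,\sigma(J+W))\ge g
\]
\end{main}

That small potentials can open gaps in one dimension is known from
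Avila--Bochi--Damanik \cite{ABD} for strictly ergodic potentials and from
Avila--Damanik \cite{AD} for bounded ones. The latter paper also proves
that pure point spectrum is generic in $\ell^\infty$. We share with
\cite{ABD} the idea of steering transfer matrices until they are uniformly
hyperbolic. What matters for us is that the gap is linear in the size of
$W$.

Here is the method. A gap of width $g$, kept open on about $1/g$ sites,
acts as a mirror for an energy interval of length $g$, and it costs
$g^2\cdot g^{-1}=g$ in $\sum W_n^2$. So the cost of reflecting a set of
energies is its Lebesgue measure. In particular, it is nearly free for the
carrier of a singular measure. Mirrors push the spectral measure onto a
much smaller set, where stronger mirrors are affordable. After finitely
many repetitions, the measure sits very near the eigenvalues of a finite
truncation, and a sparse sequence of further mirrors turns these into true
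eigenvalues.

Section~\ref{s2} proves Theorem~\ref{T4}. Section~\ref{s3} describes the
effect of mirrors on the spectral measure, and Section~\ref{s4} produces
eigenvalues. In Section~\ref{s5}, we show that this can be done while
creating almost no a.c.\ spectrum. Theorems~\ref{T1}--\ref{T3} are proved
in Section~\ref{s6}, and Section~\ref{s7} discusses their limits. Unless we
say otherwise, $c$ and $C$ are positive absolute constants which may change
from line to line.

\section{Opening a Gap}\label{s2}

We will deduce Theorem~\ref{T4} from

\begin{proposition}\label{P2.1}
There are absolute constants $K,c_0>0$ such that every finite Jacobi matrix
$B$ admits a potential with $\|W\|_\infty\le K$ for which $B+W$ has at most
one eigenvalue in $[-c_0,c_0]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T4} given Proposition~\ref{P2.1}]
Let $J$ be finite. Apply the proposition to $c_0(J-E_0)/(2g)$ and scale
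back. We get a potential of size $2Kg/c_0$ which leaves one of the
intervals $(E_0-2g,E_0)$, $(E_0,E_0+2g)$ free of spectrum. Now add the
constant $\pm g$. For infinite $J$, do this for the truncations and take a
pointwise limit of the potentials along a subsequence. The inequality
$\|(J+W-E_0)f\|\ge g\|f\|$ for finitely supported $f$ passes to the limit.
\end{proof}

Let $B$ have size $\ell$. Put $a_0=1$, $G_n(x)=b_n-a_{n-1}^2/x$, and
\[
x_0=\infty,\qquad x_n=G_n(x_{n-1})+W_n-E
\]
Then $1/x_\ell$ is the last diagonal entry of $(B+W-E)^{-1}$. Therefore, as
$E$ runs from one eigenvalue of $B+W$ to the next, $x_\ell$ takes every
value in $\bbR\cup\{\infty\}$. It suffices to choose $W$ so that $x_\ell$
omits a value for $|E|\le c_0$.

We first remove the $a_n$ and $b_n$ by a change of coordinates. Each $G_n$
is an automorphism of the upper half-plane $\bbC_+$. Define
$\zeta_n\in\bbC_+$ by $\zeta_\ell=i$ and $G_n(\zeta_{n-1})=\zeta_n+i$, and
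let
\[
X_n=\frac{x_n-\Rea\zeta_n}{\Ima\zeta_n},\qquad
Y_n=\frac{G_n(x_{n-1})-\Rea\zeta_n}{1+\Ima\zeta_n},\qquad
p_n=\frac1{1+\Ima\zeta_n}
\]
The map $X_{n-1}\mapsto Y_n$ is an automorphism of $\bbC_+$ fixing $i$, so
it is induced by a rotation matrix $R_n$. Moreover,
$X_n=(Y_n+p_n(W_n-E))/(1-p_n)$. Thus $X_n$ is the ratio of the components
of the vector $y_n$ given by $y_0=(1,0)$ and
\begin{equation}\label{2.1}
y_n=A(p_n,W_n-E)R_n\,y_{n-1}
\end{equation}
where
\[
A(p,w)=\begin{pmatrix}(1-p)^{-1/2}&0\\0&(1-p)^{1/2}\end{pmatrix}
\begin{pmatrix}1&pw\\0&1\end{pmatrix}
\]
The $p_n\in(0,1)$ and the $R_n$ depend on neither $W$ nor $E$.

Call $\sum_{n\in F}p_n$ the mass of a set $F$ of sites. Let $\delta$ be a
small absolute constant. Divide $\{1,\dots,\ell\}$ into blocks from left to
right, ending a block as soon as its mass reaches $\delta^2$. A remainder
of mass less than $\delta^2$ may be left. For a block, let $M(E)$ be the
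product of its matrices in \eqref{2.1}.

\begin{lemma}\label{L2.2}
Given a block and a unit vector $e\in\bbR^2$, one can choose $W$ on the
block, with $|W_n|\le C\delta^{-3}$, so that $r=|M(0)e|$ obeys
\begin{equation}\label{2.2}
r\ge1+\delta^2/8,\qquad \|M(0)\|\le Cr,\qquad
\|M(E)-M(0)\|\le Cr|E|
\end{equation}
for $|E|\le1$.
\end{lemma}

\begin{proof}
Let $s$ be the mass of the block. Suppose first that $s>\delta$. Then the
last site has $p\ge\delta/2$, and the other sites have mass less than
$\delta^2$. Put $W=0$ on the other sites. The vector $f=(f_1,f_2)$ to which
the last factor $A$ is applied has $|f|\ge1-C\delta^2$. At the last site
take $W=\pm1/p$, with the sign for which $|f_1\pm f_2|\ge|f|$. Then
$r\ge(1-p)^{-1/2}(1-C\delta^2)$, and \eqref{2.2} follows.

Now let $\delta^2\le s\le\delta$. We will have $\sum p_n|W_n|\le1$, so only
the first inequality in \eqref{2.2} needs proof. Let $O_n$ be the product
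of the rotations from the start of the block through site $n$, and write
$O_ne=(\cos\theta_n,\sin\theta_n)$. Up to a final rotation, $M(0)$ is the
ordered product of the matrices $O_n^{-1}A(p_n,W_n)O_n$.

If $\sum p_n\sin^2\theta_n\le s/4$, take $W=0$. Pairing with $e$, we find
\[
r\ge1+\tfrac12\sum p_n\cos2\theta_n-Cs^2\ge1+s/4-Cs^2\ge1+\delta^2/8
\]

Otherwise, the sites with $\sin^2\theta_n\ge\frac18$ have mass at least
$s/8$. By the pigeonhole principle, there are a site $k$ among them and a
set $F$ of mass $s_F\ge c\delta^3$ such that $\|O_n-O_k\|\le\delta$ for
$n\in F$. Take $W=\pm s_F^{-1}\chi_F$. The $n$-th factor then differs from
$O_k^{-1}\left(\begin{smallmatrix}1&p_nW_n\\0&1\end{smallmatrix}\right)O_k$
by $O(p_n+\delta p_n|W_n|)$. These shears commute, so the product is
\[
O_k^{-1}\begin{pmatrix}1&\pm1\\0&1\end{pmatrix}O_k+O(\delta)
\]
For one choice of sign, $r^2\ge1+\sin^2\theta_k-C\delta\ge\frac98-C\delta$.
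\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2.1}]
Apply the lemma block by block, taking for $e$ the direction in which the
solution of \eqref{2.1} with $E=0$ enters the block. Put $W=0$ on the
remainder. Let $e'=M(0)e/r$. Since $\det M(0)=1$, in the orthonormal bases
$(e,e^\perp)$ and $(e',e'^\perp)$ we have
\[
r^{-1}M(E)=\begin{pmatrix}1&\beta\\0&r^{-2}\end{pmatrix}+O(|E|),
\qquad|\beta|\le C
\]
A line of small slope $t$ is therefore sent to one whose slope is at most
\[
\frac{r^{-2}|t|+C|E|}{1-C|t|-C|E|}
\]
in absolute value. As $r\ge1+\delta^2/8$, we can choose a small $t_0$ and
then $c_0$ so that the condition $|t|\le t_0$ is preserved when
$|E|\le c_0$. It holds at the start, so it holds after the last block. The
matrix of the remainder is within $C\delta^2$ of a fixed rotation. Hence
the direction of $y_\ell$ stays in a small arc for $|E|\le c_0$.
\end{proof}

\section{Mirrors and the Concentration of Spectral Measures}\label{s3}

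In Sections~\ref{s3}--\ref{s6}, we normalize $\|J\|\le1$, and all
potentials have $\|W\|_\infty\le1$. Thus $a_n\le1$, and $H=J+W$ has
spectrum in $[-2,2]$. Let $\mu$ be its spectral measure and
$m(z)=\int(x-z)^{-1}d\mu(x)$. For an interval $Q$ of sites, $H_Q$ is the
restriction of $H$ to $\ell^2(Q)$ and $\|u\|_Q$ is the norm in that space.
We abbreviate $H_{[1,N]}$ to $H_N$. The closed $\rho$-neighborhood of a set
$F\subset\bbR$ is $B(F,\rho)$.

If two potentials agree on $[1,N]$, their spectral measures have the same
first $N$ moments. By Jackson's theorem on polynomial approximation,
\begin{equation}\label{3.1}
\biggl|\int f\,d\mu-\int f\,d\mu'\biggr|\le\frac{C\operatorname{Lip}(f)}{N}
\end{equation}

\smallskip
\noindent\textbf{Definition.} Let $0<g\le1$. A finite interval
$Q\subset\{2,3,\dots\}$ is a \emph{$g$-mirror at $E_0$} if
$\dist(E_0,\sigma(H_Q))\ge g$. Its \emph{opacity} is $g|Q|$, which we
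always take to be at least $10$.
\smallskip

By Theorem~\ref{T4}, a potential of size $C_0g$ on $Q$ makes $Q$ a
$g$-mirror at any given energy. We begin with an estimate of
Combes--Thomas type \cite{CT}, in a form with no powers of $g$ in front.

\begin{lemma}\label{L3.1}
Let $Q$ be a $g$-mirror at $E_0$, let $|z-E_0|\le g/2$, and suppose that
$(H-z)u=0$ at the interior sites of $Q$. If $d(n)$ is the distance from $n$
to the nearer endpoint of $Q$, then
\[
\|e^{gd/16}u\|_Q\le2\|u\|_Q
\]
\end{lemma}

\begin{proof}
Let $\omega=e^{gd/16}-1$ on $Q$. It vanishes at the endpoints, so
$(H_Q-z)\omega u=[H_Q,\omega]u$. Also
$|\omega_{n\pm1}-\omega_n|\le\frac g8(1+\omega_n)$. Hence
$\frac g2\|\omega u\|_Q\le\frac g4(\|\omega u\|_Q+\|u\|_Q)$, that is,
$\|\omega u\|_Q\le\|u\|_Q$.
\end{proof}

Very opaque mirrors confine $\mu$ to a neighborhood of the eigenvalues of a
truncation.

\begin{lemma}\label{L3.2}
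Let $S$ be a Borel set. Suppose that for every $E\in S$, the interval
$[1,N]$ contains a $g$-mirror of opacity at least $\tau$ at some $E_0$ with
$|E-E_0|\le g/2$. Then for every $\rho>0$,
\[
\mu\bigl(S\setminus B(\sigma(H_N),\rho)\bigr)\le CN\rho^{-2}e^{-c\tau}
\]
\end{lemma}

\begin{proof}
For $E$ in this set, $v=(H_N-E)^{-1}\delta_1$ has norm at most $1/\rho$. At
the midpoint $n$ of the mirror, Lemma~\ref{L3.1} gives
$|v_n|+|v_{n+1}|\le Ce^{-c\tau}/\rho$. Let $P_j$ be the orthonormal
polynomials of $\mu$. By Green's formula,
$a_n(v_{n+1}P_{n-1}(E)-v_nP_n(E))=1$. Therefore
$\sum_{j<N}P_j(E)^2\ge c\rho^2e^{c\tau}$. The integral of this sum against
$\mu$ is $N$, and Chebyshev's inequality finishes the proof.
\end{proof}

Lemma~\ref{L3.2} is empty unless $\tau$ is at least of order $\ln N$, which
is at first too expensive. In the next result, the leading term does not
involve the position of the mirrors.

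\begin{theorem}\label{T3.3}
Let $0<\eta\le h\le\frac14$, and let $S\subset[-3,3]$ be a union of
disjoint intervals $I$ of length $h$ with centers $E_I$. Suppose that for
each $I$, the interval $[1,N]$ contains a $4h$-mirror at $E_I$ of opacity
at least $\tau$. Put
\[
\tilde\mu(I)=\int\frac{h^2\,d\mu(x)}{(x-E_I)^2+h^2}
\]
Then
\begin{equation}\label{3.2}
\int_S[\Ima m(E+i\eta)]^{1/4}\,dE\le
Ce^{-c\tau}|S|^{3/4}\Bigl(\sum_I\tilde\mu(I)\Bigr)^{1/4}+CN\eta^{1/4}
\end{equation}
\end{theorem}

\begin{proof}
We use Kolmogorov's consequence of the weak type bound for Cauchy
transforms: for a complex measure $\nu$ and an interval $I$,
\begin{equation}\label{3.3}
\int_I\biggl|\int\frac{d\nu(x)}{x-E-i\eta}\biggr|^{1/2}dE
\le C(|I|\,\|\nu\|)^{1/2}
\end{equation}

Fix $I$, and let $Q$ be its mirror. For $E\in I$, put $z=E+i\eta$ and
$u=(H-z)^{-1}\delta_1$. Then $\Ima m(z)=\eta\|u\|^2$, and summation by
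parts gives $\eta\sum_{j>n}|u_j|^2\le|u_n||u_{n+1}|$ for $n\ge1$. Average
this over $n$ in the middle third of $Q$. By Lemma~\ref{L3.1} and
$|Q|^{-1}\le h$,
\begin{equation}\label{3.4}
\Ima m(z)\le\eta\|u\|_{[1,N]}^2+Che^{-c\tau}\|u\|_Q^2
\end{equation}
Each $u_j$ is the Cauchy transform of a measure of norm at most one. So by
\eqref{3.3}, the first term contributes at most $CN\eta^{1/4}$ to
\eqref{3.2}.

For the second term, let $P$ be the spectral projection of $H$ for
$[E_I-2h,E_I+2h]$. We have
\begin{equation}\label{3.5}
\|(1-P)u\|^2\le Ch^{-2}\tilde\mu(I),\qquad
\|P\delta_1\|^2\le C\tilde\mu(I)
\end{equation}
Consider $X=\chi_QP$ as a map from the range of $P$ to $\ell^2(Q)$. The
operator $(H_Q-E_I)X-X(H-E_I)$ has rank at most two. By iteration, $X$
differs from
\[
(H_Q-E_I)^{-j}X(H-E_I)^j
\]
by an operator of rank at most $2j$, and the displayed operator has norm at
most $2^{-j}$. Thus the singular values of $X$ obey $s_{2j+1}\le2^{-j}$.
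(This is the usual argument for matrices of low displacement rank; see
\cite{BT}.) If $e_j$ are the right singular vectors, then
\[
\|Pu\|_Q\le\sum_js_j\,|\langle e_j,(H-z)^{-1}P\delta_1\rangle|
\]
Since $\sum s_j^{1/2}\le C$, \eqref{3.3} and \eqref{3.5} yield
\[
\int_I\|u\|_Q^{1/2}\,dE\le Ch^{1/2}\tilde\mu(I)^{1/4}
\]
So the second term of \eqref{3.4} contributes at most
$Ce^{-c\tau}\sum_Ih^{3/4}\tilde\mu(I)^{1/4}$. Now apply H\"older's
inequality.
\end{proof}

\section{Sealed Potentials}\label{s4}

Our goal in this section is to convert mass lying very near $\sigma(H_N)$
into point mass. As in proofs of localization, this takes barriers and the
exclusion of resonances between successive scales. Let
\[
\rho(N)=\exp(-\ln^2N)
\]
All lengths $N$ from now on are taken larger than a suitable absolute
constant.

\smallskip
\noindent\textbf{Definition.} Let $N^{10}\le N'\le\exp(\ln^{3/2}N)$. The
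pair $(N,N')$ is a \emph{seal} for $W$ if
\begin{enumerate}
\item[(i)] for every $\lambda\in\sigma(H_N)$, the interval $(N'/2,N']$
contains an $N'^{-3/4}$-mirror at $\lambda$ of opacity at least
$N'^{1/20}$;
\item[(ii)] every normalized eigenvector $\phi$ of $H_{N'}$ with eigenvalue
in $B(\sigma(H_N),3\rho(N))$ obeys $\|\phi\|_{(N,N']}\le\rho(N)^{3/8}$.
\end{enumerate}
We say that $W$ is \emph{sealed from $N$ to $N'$} if these lengths are
joined by a finite chain of seals. It is \emph{sealed from $N$ on} if an
infinite chain of seals starts at $N$.
\smallskip

Whether $(N,N')$ is a seal depends only on the values of $W$ on $[1,N']$.
The upper bound on $N'$ makes $\rho(N)$ smaller than any fixed negative
power of $N'$ once $N$ is large. We will prove that seals are cheap, and
that they do what we want.

\begin{lemma}\label{L4.1}
Let $N^{10}\le N'\le\exp(\ln^{3/2}N)$. Let $W$ be supported in $[1,N'/2]$,
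with $|W_n|\le\frac12$ for $n>N$. There are a potential $U$ supported in
$(N'/2,N']$, with $\|U\|_\infty\le CN'^{-3/4}$, and a number
$t\in[0,N'^{-2}]$, such that $(N,N')$ is a seal for
$W+U+t\chi_{(N,N']}$.
\end{lemma}

\noindent\emph{Remark.} The sum of the squares of the added potential is at
most $CN'^{-1/2}$.

\begin{theorem}\label{T4.2}
If $W$ is sealed from $N$ on, then
\[
\mu_\cc\bigl(B(\sigma(H_N),\rho(N))\bigr)\le1/N
\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{L4.1}]
There is room in $(N'/2,N']$ for $N$ disjoint intervals of length
$\lceil N'^{4/5}\rceil$. Use Theorem~\ref{T4} to make them
$2N'^{-3/4}$-mirrors at the $N$ eigenvalues of $H_N$. This defines $U$, and
(i) holds for every allowed $t$.

Let $\lambda_j(t)$ and $\phi_j(t)$ be the eigenvalues and normalized
eigenvectors on $[1,N']$, and let $\Delta=B(\sigma(H_N),3\rho(N))$. The
eigenvalues are simple, and $\lambda_j'=\|\phi_j\|^2_{(N,N']}$. Hence, as
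in Wegner's estimate \cite{We},
\[
\int_0^{N'^{-2}}\sum_{j:\,\lambda_j(t)\in\Delta}\|\phi_j(t)\|_{(N,N']}^2\,dt
\le N'|\Delta|\le6NN'\rho(N)
\]
For some $t$, the integrand is at most $6NN'^3\rho(N)\le\rho(N)^{3/4}$.
This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.2}]
Let $N=N_0<N_1<\cdots$ be the chain and $\rho_k=\rho(N_k)$, so that
$\rho_{k+1}\le\rho_k^{100}$. Define
\[
F_0=\sigma(H_{N_0}),\qquad
F_{k+1}=\sigma(H_{N_{k+1}})\cap B(F_k,2\rho_k)
\]
A point of $B(F_k,\rho_k)$ which is within $\rho_{k+1}$ of
$\sigma(H_{N_{k+1}})$ lies in $B(F_{k+1},\rho_{k+1})$. So by (i) and
Lemma~\ref{L3.2},
\[
\mu\bigl(B(F_k,\rho_k)\setminus B(F_{k+1},\rho_{k+1})\bigr)
\le CN_{k+1}\rho_{k+1}^{-2}\exp(-cN_{k+1}^{1/20})\le1/N_{k+1}
\]
Thus $Z=\bigcap_kB(F_k,\rho_k)$ carries all but $1/N$ of the mass of
$B(F_0,\rho_0)$. It remains to show that $Z$ is finite, and this will
follow if the cardinalities of the $F_k$ are bounded.

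For $k\ge1$, let $\Pi_k$ be the spectral projection of $H_{N_k}$ for
$B(F_{k-1},3\rho_{k-1})$, and let $n_k$ be its rank. Then $\#F_k\le n_k$.
We claim that $n_{k+1}\le n_k$.

Let $\phi$ be a normalized eigenvector of $H_{N_{k+1}}$ with eigenvalue
$\lambda\in B(F_k,3\rho_k)$, and let $\psi$ be its restriction to
$[1,N_k]$. By (ii), both $\|\phi-\psi\|$ and $\|(H_{N_k}-\lambda)\psi\|$
are at most $\rho_k^{3/8}$. Since
$\dist(\lambda,F_{k-1})\le2\rho_{k-1}+3\rho_k$, the eigenvalues of
$H_{N_k}$ not belonging to $\Pi_k$ are at distance at least $\rho_{k-1}/2$
from $\lambda$. The distance from $\phi$ to the range of $\Pi_k$ is
therefore at most $\rho_k^{3/8}(1+2/\rho_{k-1})\le\rho_k^{1/4}$. Summing
$\|\Pi_k\phi\|^2$ over the $n_{k+1}$ orthonormal vectors $\phi$, we get
\[
n_k\ge n_{k+1}-N_{k+1}\rho_k^{1/2}>n_{k+1}-1
\]
which proves the claim.
\end{proof}

\section{Seals and the Absolutely Continuous Spectrum}\label{s5}

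An infinite chain of seals need not be a trace class perturbation, so it
might create a.c.\ spectrum. Here we show that the seals can be placed so
as to create very little.

\begin{theorem}\label{T5.1}
Let $\delta>0$. Every potential on $[1,N]$ has an extension $W$ which is
sealed from $N$ on and obeys
\[
\sum_{n>N}W_n^2\le1/N,\qquad|\Sigma(J+W)\setminus\Sigma(J)|\le\delta
\]
\end{theorem}

The reason is that two widely interlaced modifications cannot both create
a.c.\ spectrum at the same energies.

\begin{proposition}\label{P5.2}
Let $U_1,U_2$ be bounded potentials. Suppose that for all large $n$, at
least one of them vanishes on $[n,n^{300}]$. Then
\[
\Sigma(J+U_1)\cap\Sigma(J+U_2)\subset\Sigma(J)
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T5.1} given Proposition~\ref{P5.2}]
Fix an integer $l>4/\delta$ and put $q=400$. By repeated use of
Lemma~\ref{L4.1}, extend the potential so that it is sealed from $N$ to
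some $L$ with $\ln^{1/2}L\ge q^l$. For each $\alpha=1,\dots,l$, continue by
the same lemma along the chain
\[
L,\quad L^{q^\alpha},\quad L^{q^{\alpha+l}},\quad L^{q^{\alpha+2l}},\quad\dots
\]
Call the result $W^\alpha$. The bound on the sum of squares follows from
the remark after Lemma~\ref{L4.1}.

Let $U_\alpha$ be the sum of the potentials $U$ used beyond $L$. Then
$W^\alpha-U_\alpha\in\ell^1$, so $\Sigma(J+W^\alpha)=\Sigma(J+U_\alpha)$ by
the Kato--Rosenblum theorem. Since $q>300$, no interval $[n,n^{300}]$ meets
the supports of two different $U_\alpha$. By Proposition~\ref{P5.2}, the
$l$ sets $\Sigma(J+W^\alpha)\setminus\Sigma(J)$ are essentially disjoint
subsets of $[-2,2]$. One of them has measure at most $4/l$.
\end{proof}

For the proof of Proposition~\ref{P5.2}, we need an area theorem of
Gonz\'alez--Nicolau \cite{GN}, whose short proof in our setting we include.
Let $\Gamma(x)=\{t+iy:|t-x|<y<1\}$.

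\begin{lemma}\label{L5.3}
Let $f$ be a positive harmonic function on $\bbC_+$. For a.e.\ $x$, we have
$f(x+i0)>0$ if and only if $\iint_{\Gamma(x)}|\nabla\ln f|^2<\infty$.
\end{lemma}

\begin{proof}
The function $f$ has finite nontangential limits a.e., so
$\iint_{\Gamma(x)}|\nabla f|^2<\infty$ a.e.\ by the classical area theorem
\cite[Ch.~VII]{St}. Where the limit is positive, $f$ is bounded below on
$\Gamma(x)$. This proves one direction.

Conversely, suppose the integral is finite on a bounded set $A$. The point
of density argument of \cite[Ch.~VII]{St} gives a compact $K\subset A$,
with $|A\setminus K|$ as small as we like, such that
$\iint_\Omega y|\nabla\ln f|^2<\infty$. Here $\Omega$ is a union of
congruent truncated cones with vertices in $K$, and so a finite union of
Lipschitz domains. We have $-\Delta\ln f=|\nabla\ln f|^2$, and the Green's
function of $\Omega$ is dominated by that of $\bbC_+$. Hence the Green
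potential of $|\nabla\ln f|^2$ in $\Omega$ is finite, and $\ln f$ has a
harmonic minorant $h$ there. The positive harmonic function $f-h$ has
finite nontangential limits a.e.\ on $\partial\Omega$. So $h$ has finite
vertical limits a.e.\ on $K$, and $f\ge e^h$ has positive ones.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P5.2}]
Put $J_\alpha=J+U_\alpha$. We may assume $|\Sigma(J_1)|>0$. Then
$\inf a_n>0$, for otherwise a trace class perturbation would split $J_1$
into finite blocks \cite{Do}.

For $y=\Ima z>0$, let $u$ be a nonzero solution of $Ju=zu$ which is square
summable at infinity. It has a value $u_0$, with the convention $a_0=1$. If
$m$ is the $m$-function of $J$, then
\begin{equation}\label{5.1}
\Ima m=\frac{y\|u\|^2}{|u_0|^2},\qquad
\kappa(z)\equiv y\,|\nabla\ln\Ima m|=\frac{y|m'|}{\Ima m}
=\frac{|\sum_{j\ge1}u_j^2|}{\sum_{j\ge1}|u_j|^2}
\end{equation}
Define $m_\alpha$ and $\kappa_\alpha$ in the same way for $J_\alpha$. By
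Lemma~\ref{L5.3}, it suffices to show that for a.e.\
$x\in\Sigma(J_1)\cap\Sigma(J_2)$,
\begin{equation}\label{5.2}
\kappa(z)\le\kappa_1(z)+\kappa_2(z)+Cy^{3/8}
\qquad(z\in\Gamma(x),\ y\text{ small})
\end{equation}
In this proof, constants may depend on $x$ and on the three matrices.

Let $T(n,k;z)$ be the transfer matrix of $J$ taking $(u_{k+1},a_ku_k)$ to
$(u_{n+1},a_nu_n)$, and let $T_\alpha$ be that of $J_\alpha$. These have
determinant one. The entries of $T_\alpha(n,0;x)$ are bounded multiples of
orthonormal polynomials for $J_\alpha$ and for $J_\alpha$ with its first
row and column removed. These two matrices have the same $\Sigma$. So, as
in Last--Simon \cite{LS}, $\sum n^{-2}\|T_\alpha(n,0;x)\|^2<\infty$ for
a.e.\ $x\in\Sigma(J_\alpha)$. Fix $x$ for which this holds, and for which
$m_\alpha$ has a nontangential limit in $\bbC_+$, for both $\alpha$.

Then $\|T_\alpha(n,k;x)\|\le Cn^2$ for $k\le n$. If $n$ is large and
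$k=\lceil n^{1/300}\rceil$, then $T(n,k;x)$ equals one of the
$T_\alpha(n,k;x)$. By induction, $\|T(n,0;x)\|\le Cn^3$. Gronwall's
inequality now gives
\begin{equation}\label{5.3}
\|T(j,k;z)\|+\|T_\alpha(j,k;z)\|\le Cn^6
\qquad(0\le j,k\le n,\ |z-x|\le n^{-8})
\end{equation}

Let $z\in\Gamma(x)$ with $y$ small. Put $n=\lfloor y^{-1/100}\rfloor$, and
choose $\alpha$ with $U_\alpha=0$ on $[n,n^{300}]$. Let $u$ and $v$ be the
square summable solutions for $J$ and $J_\alpha$, normalized by
$u_n=v_n=1$. The Combes--Thomas bound gives
$|u_j|\le Cy^{-1}e^{-cy(j-n)}$ for $j>n$. Since $n^{300}-n\ge y^{-2}$, the
resolvent identity on $\ell^2((n,\infty))$ shows that
$\|u-v\|_{(n,\infty)}\le1$. With $R^2=1+|v_{n+1}|^2$, \eqref{5.3} then
yields
\[
\|u-v\|^2\le Cn^{13}R^2
\]
On the other hand, $|v_1|=|m_\alpha(z)v_0|\le C|v_0|$, so
$R^2\le Cn^{12}|v_0|^2$ by \eqref{5.3}. By \eqref{5.1},
$|v_0|^2\le Cy\|v\|^2$. Altogether,
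\[
\|u-v\|^2\le Cn^{25}y\,\|v\|^2\le Cy^{3/4}\|v\|^2
\]
By the last expression in \eqref{5.1},
$|\kappa-\kappa_\alpha|\le4\|u-v\|/\|v\|$. This proves \eqref{5.2}.
\end{proof}

\section{Trapping, and the Proofs of Theorems~\ref{T1}--\ref{T3}}\label{s6}

We now combine Sections~\ref{s2}--\ref{s4}. The result says that most of
the spectral mass on a compact set can be made into point mass, at a cost
proportional to the Lebesgue measure of the set.

\begin{theorem}[Trapping]\label{T6.1}
Let $\mu$ be the spectral measure of $J+W^0$. Let $K\subset[-2,2]$ be
compact, $O\supset K$ open, $0<\theta\le\frac12$, and $\delta>0$. There is
an $N_1$ with the following property. If $N\ge N_1$ and $W$ is a potential
on $[1,N]$ which agrees with $W^0$ on $[1,N_1]$, then $W$ has an extension
to some $[1,N']$ such that
\begin{enumerate}
\item[(a)] $W$ is sealed from $N$ to $N'$;
\item[(b)] $|W_n|\le\delta$ on $(N,N']$, and
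$\sum_{N<n\le N'}W_n^2\le C|K|\ln(1/\theta)+\delta$;
\item[(c)] for every further extension which is sealed from $N'$ on, the
spectral measure $\mu'$ obeys
$\mu'_\pp(O)\ge(1-\theta)\mu(K)-\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\delta'$ be small in terms of $\delta$ and $\theta$, and put
$s_0=|K|+\delta'$ and $M=\mu(K)+\delta'$. Choose $0<d<\frac13$ so that
$K^*=B(K,3d)$ lies in $O$ and has $|K^*|<s_0$ and $\mu(K^*)<M$. By
\eqref{3.1}, if $N_1$ is large, the measure $\mu'$ of any potential
agreeing with $W^0$ on $[1,N_1]$ obeys
\begin{equation}\label{6.1}
\mu'(B(K,d))\ge\mu(K)-\delta',\qquad\mu'(K^*)\le M
\end{equation}
We will enlarge $N_1$ below, depending only on the quantities already
chosen.

Define
\begin{gather*}
L_0=N^{10},\qquad L_{i+1}=L_i^{100},\qquad h_i=L_i^{-1/2}\\
\theta_i=2^{-i-1}\theta,\qquad s_{i+1}=\theta_is_i
\end{gather*}
An $i$-cell is an interval $[kh_i,(k+1)h_i)$ with $k$ an integer. Each
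$i$-cell is a union of $(i+1)$-cells. We will construct $W$ on $[1,L_i]$,
sealed from $N$ to $L_i$, and a union $S_i$ of $i$-cells, such that
\begin{equation}\label{6.2}
|S_i|\le s_i,\qquad S_i\subset B(K,d+h_0+\dots+h_i)\subset B(K,2d)
\end{equation}
and such that, for \emph{every} extension of $W$ beyond $L_i$,
\begin{equation}\label{6.3}
\mu'(S_i)\ge\mu(K)-\delta'-\sum_{k<i}(\theta_kM+Ch_{k+1})
\end{equation}
To start, make $(N,L_0)$ a seal by Lemma~\ref{L4.1}, and let $S_0$ be the
union of the $0$-cells which meet $B(K,d)$.

\smallskip
\noindent\emph{Reflecting $S_i$.} Given $10\le\tau\le\ln^3L_i$, we extend
$W$ as follows. For each cell of $S_i$, take an interval of
$\lceil\tau/h_i\rceil$ sites, and use Theorem~\ref{T4} to make it an
$8h_i$-mirror at the center of the cell. There are at most $6/h_i$ cells,
so these intervals fit disjointly into $(L_i,L_i^2]$. Then make
$(L_i,L_{i+1})$ a seal by Lemma~\ref{L4.1}. After the shift $t$ of that
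lemma, our intervals are still $4h_i$-mirrors of opacity at least $\tau$.
The new values of $W$ are $O(h_i)$, and the sum of their squares is at most
\begin{equation}\label{6.4}
Ch_i^2\cdot\frac{s_i}{h_i}\cdot\frac{\tau}{h_i}+CL_{i+1}^{-1/2}
=Cs_i\tau+Ch_{i+1}
\end{equation}

\smallskip
\noindent\emph{The inductive step.} Reflect $S_i$ with
$\tau=C_1\ln(1/\theta_i)$, where $C_1$ is a large absolute constant. Let
$\nu$ be the spectral measure obtained by putting $W=0$ beyond $L_{i+1}$,
and let $\eta=h_{i+1}$. By \eqref{6.1} and \eqref{6.2}, the sum of
$\tilde\nu(I)$ over the cells $I$ of $S_i$ is at most
$C\nu(K^*)+Ch_i/d\le CM$.

Call an $(i+1)$-cell in $S_i$ heavy if its $\nu$-measure exceeds
$\theta_iM\eta/s_i$, and let $T$ be the union of the heavy cells. Then
$\nu(S_i\setminus T)\le\theta_iM$. On $T$, we have
$\Ima m_\nu(E+i\eta)\ge\theta_iM/(2s_i)$. So Theorem~\ref{T3.3}, with
$L_i^2$ in place of $N$, gives
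\[
|T|\Bigl(\frac{\theta_iM}{2s_i}\Bigr)^{1/4}
\le Ce^{-c\tau}s_i^{3/4}M^{1/4}+CL_i^{-10}
\]
Now $\ln(1/s_i)$ grows quadratically in $i$, while $\ln L_i=100^i\ln L_0$.
Hence, if $C_1$ and $N_1$ are large, then $3|T|\le\theta_is_i$ for every
$i$. Let $S_{i+1}$ consist of the heavy cells and their neighbors. Then
\eqref{6.2} holds for $i+1$.

Apply \eqref{3.1} to the function $\max(0,1-\dist(\cdot,T)/\eta)$. It
shows that $\mu'(S_{i+1})\ge\nu(T)-Ch_{i+1}$ for every extension beyond
$L_{i+1}$. Since $\nu$ obeys \eqref{6.3}, we obtain \eqref{6.3} for $i+1$.

\smallskip
\noindent\emph{The last step.} We have $s_i\le2^{-i^2/2}s_0$, so there is
an $i$ with $s_i\ln^3L_i\le\delta'$. Stop the induction there, reflect
$S_i$ with $\tau=\ln^3L_i$, and put $N'=L_{i+1}$. Then (a) holds. By
\eqref{6.4}, the total cost is at most
\[
C\sum_ks_k\ln(1/\theta_k)+C\delta'+Ch_0\le Cs_0\ln(1/\theta)+C\delta'+Ch_0
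\]
which gives (b).

Consider any extension which is sealed from $N'$ on. By Lemma~\ref{L3.2},
\[
\mu'\bigl(S_i\setminus B(\sigma(H_{N'}),\rho(N'))\bigr)
\le CN'\exp(2\ln^2N'-c\ln^3L_i)\le1/N'
\]
With Theorem~\ref{T4.2}, this gives $\mu'_\cc(S_i)\le2/N'$. Since
$S_i\subset O$ and $\sum\theta_k=\theta$, (c) follows from \eqref{6.3}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{T2} and \ref{T3}]
Both statements are unaffected by scaling, so we keep $\|J\|\le1$, with
equality in the case of Theorem~\ref{T3}. Let $v=\Lambda\chi_\Sigma$, where
we take $\Lambda=0$ for Theorem~\ref{T2}. Let $\delta_j>0$ be small numbers
which decrease rapidly.

We construct potentials $W^j$, starting from $W^0=0$. Each agrees with its
predecessor on a long initial interval, and for $j\ge1$ it comes with an
infinite chain of seals. We will have
\begin{equation}\label{6.5}
|\Sigma(J+W^j)\setminus\Sigma|\le\delta_j
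\end{equation}
Let $\mu^j$ be the spectral measure of $J+W^j$, let $w_j$ be the density of
its a.c.\ part, and put
\[
r_j=\int w_j\,dE,\qquad A_j=\{w_j>v\},\qquad e_j=\int_{A_j}w_j\,dE
\]

\smallskip
\noindent\emph{From $W^j$ to $W^{j+1}$.} Write $\delta=\delta_j$. Choose
disjoint compact sets $K_1$ and $K_2\subset A_j$ with
\[
|K_1|=0,\qquad\mu^j(K_1)\ge1-r_j-\delta,\qquad\mu^j(K_2)\ge e_j-\delta
\]
Choose disjoint open sets $O_k\supset K_k$ with
$\mu^j(\overline{O_1})\le1-r_j+\delta$. Let $\chi$ be a Lipschitz function
with $0\le\chi\le1$ which equals $1$ on $K_1$ and vanishes off $O_1$. Let
$\mathcal F$ be the set of functions $f$ with $0\le f\le1$ and
$\operatorname{Lip}(f)\le1$.

Take a large $N\ge\delta^{-2}$. For $j\ge1$, take it in the chain of $W^j$
and beyond all the lengths $N'$ from earlier uses of Theorem~\ref{T6.1}. By
\eqref{3.1}, we can arrange that
\begin{equation}\label{6.6}
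\mu'(O_1)\le1-r_j+2\delta,\qquad
\int f(1-\chi)\,d\mu'\le\int fw_j\,dE+2\delta\quad(f\in\mathcal F)
\end{equation}
for every potential which agrees with $W^j$ on $[1,N]$.

Keep $W^j$ on $[1,N]$. Extend it by Theorem~\ref{T6.1} for
$(K_1,O_1,\theta=\delta)$, and then again for $(K_2,O_2,\theta=\frac12)$,
both times with $\mu=\mu^j$. Finally, extend it to infinity by
Theorem~\ref{T5.1}, so that \eqref{6.5} holds for $j+1$. The result is
$W^{j+1}$. Its new values are at most $\delta_j$ in size, and the sum of
their squares is at most
\begin{equation}\label{6.7}
C|A_j|+3\delta_j
\end{equation}

Let $W$ be the pointwise limit of the $W^j$, and let $\mu$ be the spectral
measure of $J+W$. The chains of seals join up, so $W$ is sealed from each
$N'$ on. Thus conclusion (c) applies both to $\mu'=\mu^{j+1}$ and to
$\mu'=\mu$, and it gives
\begin{equation}\label{6.8}
\mu'_\pp(O_1)\ge1-r_j-3\delta_j,\qquad
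\mu'_\pp(O_2)\ge\tfrac12e_j-2\delta_j
\end{equation}

\smallskip
\noindent\emph{The spectral measure.} With $\mu'=\mu^{j+1}$, \eqref{6.8}
implies
\begin{equation}\label{6.9}
r_{j+1}\le r_j-\tfrac12e_j+5\delta_j
\end{equation}
and so $e_j\to0$. With $\mu'=\mu$, \eqref{6.6} and \eqref{6.8} give
$\mu_\cc(O_1)\le5\delta_j$. Hence, for $f\in\mathcal F$,
\[
\int f\,d\mu_\cc\le\mu_\cc(O_1)+\int f(1-\chi)\,d\mu
\le\int fv\,dE+e_j+7\delta_j
\]
Letting $j\to\infty$, we conclude that $d\mu_\cc\le v\,dE$.

\smallskip
\noindent\emph{The cost in Theorem~\ref{T2}.} Here $\mu_\cc=0$. Since
$|A_j|\le4$, \eqref{6.7} gives
\[
\sum_n\varphi(|W_n|)\le C\sum_j\,\sup_{0<t\le\delta_j}\varphi(t)/t^2
\]
This is less than $\varepsilon$ for suitable $\delta_j$.

\smallskip
\noindent\emph{The cost in Theorem~\ref{T3}.} Put $D=|\Sigma|$. By
\eqref{6.5},
\[
|A_j|\le\min(D,e_j/\Lambda)+\delta_j
\]
If $D=0$, we are done. Otherwise, let $\Psi(r)=D\ln(1+r/(\Lambda D))$. This
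function is concave and increasing, with $\Psi'\le1/\Lambda$. Since
$r_j\le e_j+\Lambda D$,
\[
\Psi(r_j)-\Psi(r_j-\tfrac12e_j)\ge\frac{De_j}{2(2\Lambda D+e_j)}
\ge\tfrac16\min(D,e_j/\Lambda)
\]
By \eqref{6.9}, the left side is at most
$\Psi(r_j)-\Psi(r_{j+1})+5\delta_j/\Lambda$. Summing \eqref{6.7} over $j$,
we obtain
\[
\sum_nW_n^2\le C\Psi(1)+C(1+\Lambda^{-1})\sum_j\delta_j
\]
which is \eqref{1.2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The first term on the right of \eqref{1.2} is at most $C\|J\|/\Lambda$.
Take $\Lambda$ large.
\end{proof}

\section{The Limits of the Main Theorems}\label{s7}

We close with two observations, both simple consequences of known results.
The first shows that the logarithm in \eqref{1.2} has the right order as
$\Lambda\downarrow0$.

\begin{proposition}\label{P7.1}
If $W\in\ell^2$ and the a.c.\ density of $J_0+W$ is at most $\Lambda$, then
$\sum_nW_n^2\ge2\ln(1/\Lambda)-C$.
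\end{proposition}

\begin{proof}
Let $w$ be the density. If we drop the nonnegative eigenvalue term from the
$P_2$ sum rule (\cite{KS}, or \cite[Theorem~4.5]{SZ}), it reads
\[
\frac14\sum_nW_n^2\ge\frac1{4\pi}\int_{-2}^2
\ln\biggl(\frac{\sqrt{4-E^2}}{2\pi w(E)}\biggr)\sqrt{4-E^2}\,dE
\]
The right side is at least $\frac12\ln(1/\Lambda)-C$.
\end{proof}

The second shows that the Carey--Pincus theorem, in its original form,
fails for Jacobi matrices. The example is a sparse potential of the kind
introduced by Pearson \cite{Pe}.

\begin{proposition}\label{P7.2}
Let $a_n\equiv1$, let $b_n=1$ if $n$ is a factorial, and let $b_n=0$
otherwise. Every Jacobi matrix $\tilde J$ with $\tilde J-J$ in the trace
class has purely singular continuous spectrum filling $(-2,2)$.
\end{proposition}

\begin{proof}
The long free stretches put $[-2,2]$ in the essential spectrum. A Jacobi
matrix whose entries take finitely many values and are not eventually
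periodic has no a.c.\ spectrum (Remling \cite{Re}). So $J$ has none, and
neither has $\tilde J$.

Fix $E\in(-2,2)$, and use a norm on $\bbR^2$ in which the free one-step
transfer matrix is an isometry. Away from the factorials, the one-step
matrices of $\tilde J$ differ from the free one by a summable sequence. So
a nonzero solution obeys $|u_n|^2+|u_{n+1}|^2\ge\gamma^k$ for
$k!\le n<(k+1)!$, with some $\gamma>0$. Since
$\sum_kk!\,\gamma^k=\infty$, $E$ is not an eigenvalue.
\end{proof}

By Theorem~\ref{T1}, this same matrix acquires a complete set of
eigenvectors after an arbitrarily small $\ell^2$ change of its diagonal. We
expect, but have not proved, that for each $p<2$ there is a Jacobi matrix
whose singular continuous spectrum cannot be removed by any $\ell^p$
perturbation.

\begin{thebibliography}{99}

\bibitem{ABD} A.~Avila, J.~Bochi, and D.~Damanik, \emph{Cantor spectrum for
Schr\"odinger operators with potentials arising from generalized
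skew-shifts}, Duke Math. J. \textbf{146} (2009), 253--280.

\bibitem{AD} A.~Avila and D.~Damanik, \emph{Pure point spectrum is
generic}, arXiv:2606.12121.

\bibitem{BT} B.~Beckermann and A.~Townsend, \emph{On the singular values of
matrices with displacement structure}, SIAM J. Matrix Anal. Appl.
\textbf{38} (2017), 1227--1248.

\bibitem{BL} J.~Breuer and Y.~Last, \emph{Stability of spectral types for
Jacobi matrices under decaying random perturbations}, J. Funct. Anal.
\textbf{245} (2007), 249--283.

\bibitem{CP} R.~W.~Carey and J.~D.~Pincus, \emph{Unitary equivalence modulo
the trace class for self-adjoint operators}, Amer. J. Math. \textbf{98}
(1976), 481--514.

\bibitem{CT} J.~M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math.
Phys. \textbf{34} (1973), 251--270.

\bibitem{DG} D.~Damanik and A.~Gorodetski, \emph{An extension of the
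Kunz--Souillard approach to localization in one dimension and applications
to almost-periodic Schr\"odinger operators}, Adv. Math. \textbf{297}
(2016), 149--173.

\bibitem{DK} P.~Deift and R.~Killip, \emph{On the absolutely continuous
spectrum of one-dimensional Schr\"odinger operators with square summable
potentials}, Comm. Math. Phys. \textbf{203} (1999), 341--347.

\bibitem{DSS} F.~Delyon, B.~Simon, and B.~Souillard, \emph{From power pure
point to continuous spectrum in disordered systems}, Ann. Inst.
H.~Poincar\'e Phys. Th\'eor. \textbf{42} (1985), 283--309.

\bibitem{Do} J.~Dombrowski, \emph{Quasitriangular matrices}, Proc. Amer.
Math. Soc. \textbf{69} (1978), 95--96.

\bibitem{GN} M.~J.~Gonz\'alez and A.~Nicolau, \emph{Multiplicative square
functions}, Rev. Mat. Iberoamericana \textbf{20} (2004), 673--736.

\bibitem{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators},
2nd ed., Springer, Berlin, 1976.

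\bibitem{KS} R.~Killip and B.~Simon, \emph{Sum rules for Jacobi matrices
and their applications to spectral theory}, Ann. of Math. \textbf{158}
(2003), 253--321.

\bibitem{KLS1} A.~Kiselev, Y.~Last, and B.~Simon, \emph{Modified Pr\"ufer
and EFGP transforms and the spectral analysis of one-dimensional
Schr\"odinger operators}, Comm. Math. Phys. \textbf{194} (1998), 1--45.

\bibitem{KLS2} A.~Kiselev, Y.~Last, and B.~Simon, \emph{Stability of
singular spectral types under decaying perturbations}, J. Funct. Anal.
\textbf{198} (2003), 1--27.

\bibitem{LS} Y.~Last and B.~Simon, \emph{Eigenfunctions, transfer matrices,
and absolutely continuous spectrum of one-dimensional Schr\"odinger
operators}, Invent. Math. \textbf{135} (1999), 329--367.

\bibitem{Pe} D.~B.~Pearson, \emph{Singular continuous measures in
scattering theory}, Comm. Math. Phys. \textbf{60} (1978), 13--36.

\bibitem{Re} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi
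matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem{S82} B.~Simon, \emph{Some Jacobi matrices with decaying potential
and dense point spectrum}, Comm. Math. Phys. \textbf{87} (1982), 253--258.

\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum
under rank one perturbations and localization for random Hamiltonians},
Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

\bibitem{SZ} B.~Simon and A.~Zlato\v{s}, \emph{Sum rules and the Szeg\H{o}
condition for orthogonal polynomials on the real line}, Comm. Math. Phys.
\textbf{242} (2003), 393--423.

\bibitem{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton Univ. Press, Princeton, 1970.

\bibitem{We} F.~Wegner, \emph{Bounds on the density of states in disordered
systems}, Z. Phys. B \textbf{44} (1981), 9--15.

\end{thebibliography}

\end{document}
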